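\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[T1]{fontenc}

\title{Non-linear similarity of unitary operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\IN}{\mathbb N}\newcommand{\IZ}{\mathbb Z}\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}\newcommand{\IE}{\mathbb E}
\newcommand{\CA}{\mathcal A}\newcommand{\CM}{\mathcal M}\newcommand{\CR}{\mathcal R}
\newcommand{\eps}{\varepsilon}\newcommand{\dist}{\operatorname{dist}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoreme}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
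\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We solve the topological conjugacy problem for unitary operators with continuous spectrum. More generally, we classify the orthogonal representations of any abelian group on separable Hilbert space that have no eigenvalue of finite multiplicity: two of them are conjugate by a homeomorphism if and only if their non-zero vectors realize the same families of rigidity sequences. In particular, spectral multiplicity is not a topological invariant in this class. The proof rests on an equivariant absorption theorem for actions that need not be proper. We also work out several examples.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\noindent
Two linear operators $U$ and $V$ are topologically conjugate, or non-linearly similar, if $hU=Vh$ for some homeomorphism $h$. The problem of deciding when this happens goes back to Poincar\'e and de Rham \cite{deRham}; see Robbin's survey \cite{Robbin}. In finite dimensions, Kuiper--Robbin \cite{KuiperRobbin} reduced it to periodic operators, and the corresponding problem for flows was solved by Ladis \cite{Ladis} and Kuiper \cite{Kuiper}, see also \cite{BergerWynne}. Cappell--Shaneson \cite{CappellShaneson} discovered periodic operators that are topologically but not linearly conjugate, and this case is treated in depth by Hambleton--Pedersen \cite{HambletonPedersen}. Away from roots of unity, on the other hand, isometries are rigid:

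\begin{theoreme}[Kuiper--Robbin]
Two orthogonal operators on $\IR^n$ without non-zero periodic vectors are topologically conjugate if and only if they are linearly conjugate.
\end{theoreme}

Much less is known in infinite dimensions, where the work we are aware of concerns special classes, such as hyperbolic operators \cite{Robbin} or diagonal operators \cite{XinHou}. The new phenomenon for unitary operators is continuous spectrum. If a unitary has no non-zero recurrent vector, then it acts freely and properly on the unit sphere. The quotient is a Hilbert manifold, and Henderson's classification of such manifolds \cite{Henderson} can be applied. However, a generic unitary has continuous spectrum while all of its vectors are recurrent, see \cite{Nadkarni}. Its orbit space is not Hausdorff, and there is no slice theorem. To our knowledge, it has not even been decided whether such an operator $U$ can be topologically distinguished from $U\oplus U$.

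In this paper, we settle the problem for all unitary operators with continuous spectrum. For a vector $v$, let $\CR(v)$ be the set of its \emph{rigidity sequences}, that is, of the integer sequences $(n_j)_j$ with $U^{n_j}v\to v$. This set is evidently preserved by topological conjugacies. Our main result says that there is no other obstruction:

\begin{theoreme}[cf.~\ref{main}]
Let $U$ and $V$ be unitary or orthogonal operators on separable Hilbert spaces $H$ and $H'$, neither of which has an eigenvalue of finite multiplicity. Then $U$ and $V$ are topologically conjugate if and only if
\[
\{\CR(v)\mid 0\neq v\in H\}=\{\CR(v')\mid 0\neq v'\in H'\}.
\]
\end{theoreme}

In fact, \ref{main} holds for representations of any abelian group, so it also covers unitary flows. The invariant depends only on the maximal spectral type. Thus every $U$ as above is topologically conjugate to $U\oplus U$, and the countably infinite multiples of arbitrary unitary operators are completely classified. How much of the spectral type is remembered varies between two extremes: nothing for absolutely continuous spectrum, and everything, up to complex conjugation, for measures on Kronecker sets. Eigenvalues of finite multiplicity lead back to the finite-dimensional problem, and we do not treat them.

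The overall strategy is that of Toru\'nczyk's characterization of Hilbert space \cite{Torunczyk81}, in the form given by Edwards \cite{Edwards}: a general position property implies, by Bing's shrinking method, that a space absorbs a model factor. We also use devices of Klee \cite{Klee}, Bessaga \cite{Bessaga}, Anderson--Schori \cite{AndersonSchori} and Toru\'nczyk \cite{Torunczyk74}. These results cannot be applied to an orbit space here, so we prove the equivariant statements that we need. The main new ingredient is the general position argument. If $U$ has simple spectrum, there is no room to perturb a map in a direction orthogonal to the cyclic subspaces of its values. Instead, we perturb by rapidly oscillating spectral multipliers, and detect the perturbation through the spectral densities of the resulting vectors.

The first section fixes terminology and provides tools for approximating and extending equivariant maps. The second section contains the general position argument. In the third section, we use it to prove the absorption theorem. The classification is deduced in the fourth section, and the fifth section is devoted to examples.

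\section{Preliminaries}

\begin{nota}
The following conventions are in force throughout.
\begin{itemize}[leftmargin=*]
\item $G$ is an abelian group, without topology. A \emph{representation} is a separable real Hilbert space with an orthogonal $G$-action. Unitary representations are viewed as real ones, and $\IR$ and $\ell^2$ carry the trivial action.
\item $S(H)$ is the unit sphere of $H$, and $\ell^2(H)$ is the countably infinite multiple of $H$.
\item A \emph{$G$-space} is a separable metric space with an isometric $G$-action. Finite products carry the sum of the metrics.
\item All \emph{maps} and \emph{homeomorphisms} are continuous and equivariant. The symbol $\cong$ denotes the existence of such a homeomorphism.
\end{itemize}
\end{nota}

\begin{defi}
The \emph{rigidity type} $\CR(z)$ of a point $z$ in a $G$-space is the set of all sequences $(g_j)_j$ in $G$ with $g_jz\to z$. For a representation $H$, we set
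\[
\CR(H)=\{\CR(v)\mid 0\neq v\in H\}.
\]
A $G$-space $Z$ is \emph{$H$-admissible} if $\CR(z)\in\CR(H)$ for all $z\in Z$. We call $H$ \emph{diffuse} if $H\ne0$ and, for every character of $G$, the corresponding eigenspace in the complexification of $H$ is zero or infinite-dimensional.
\end{defi}

\begin{rem}\label{spectral}
Let $H$ be diffuse, and let $(\Omega,\mu)$ be a standard non-atomic probability space. Then the real algebra $\CA=L^\infty(\Omega,\mu)$ acts faithfully and normally on $H$ by self-adjoint operators commuting with $G$, in such a way that it contains all the operators $c_g=2-g-g^{-1}$.

For $v,w\in H$, define $(v|w)\in L^1(\Omega,\mu)$ by $\langle mv,w\rangle=\int m\,(v|w)\,d\mu$ for $m\in\CA$. This pairing is symmetric, positive, $\CA$-bilinear and $G$-invariant, with $\|(v|w)\|_1\le\|v\|\|w\|$. We have $0\le c_g\le4$ and
\begin{equation}\label{eq:disp}
\|gv-v\|^2=\int c_g\,(v|v)\,d\mu .
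\end{equation}
Moreover, $\CR(H)$ is closed under non-empty countable intersections.
\end{rem}
\begin{proof}
Let $q$ be a minimal projection in the weakly closed unital algebra generated by the $c_g$. All characters of $G$ in the joint spectrum of $G$ on $qH$ have the same real part. By linear independence of characters, they form a pair $\{\chi,\bar\chi\}$. As $H$ is diffuse, $qH$ can be identified with $L^2([0,1];V)$ for an irreducible representation $V$ of dimension at most two. Adjoining $L^\infty[0,1]$ for each such $q$, we obtain a non-atomic commutative algebra with separable predual. This is $\CA$.

By \eqref{eq:disp}, we have $g_jv\to v$ if and only if $c_{g_j}\to0$ in measure on the support of $(v|v)$. Given unit vectors $v_n$, choose disjoint subsets $A_n$ of their supports with the same union as these supports. Then $v=\sum_n2^{-n}1_{A_n}v_n$ is non-zero and satisfies $\CR(v)=\bigcap_n\CR(v_n)$.
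\end{proof}

\begin{defi}
A \emph{gauge} on a $G$-space $Y$ is an invariant function $\eps:Y\to(0,1]$ with Lipschitz constant at most $1/10$. For maps $f,f':Z\to Y$, we write $f'\approx_\eps f$ if $d(f'(z),f(z))\le\eps(f(z))$ for all $z$. We call $f$ \emph{approximable} by a set $\CM$ of maps if for every gauge $\eps$ there is $f'\in\CM$ with $f'\approx_\eps f$.
\end{defi}

\begin{rem}\label{gauges}
An invariant function $\varphi:Y\to(0,\infty]$ that is locally bounded away from zero dominates a gauge, namely
\[
y\mapsto\inf_w\big(\min(1,\varphi(w))+d(y,w)/10\big).
\]
We use this without further comment to choose small invariant functions and, by passing to reciprocals, large ones. It also shows that approximability does not depend on the choice of invariant metric on $Y$, and that it is preserved under composition with maps.
\end{rem}

\begin{defi}
A \emph{relation} on $Z$ is a subset $R\subset Z\times Z$ that is invariant under the diagonal action. A map $f:Z\to Y$ \emph{separates} $R$ if there is no sequence $(z_j,z_j')\in R$ such that $f(z_j)$ and $f(z_j')$ converge to the same point of $Y$.
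\end{defi}

The next lemma is the Baire category argument behind Bing's shrinking criterion.

\begin{lemma}[cf.~{\cite[Section 1]{Torunczyk81}}]\label{baire}
Let $Z$ and $Y$ be $G$-spaces.
\begin{enumerate}
\item If $f:Z\to Y$ separates $R$, then there is a gauge $\eps$ such that every $f'\approx_\eps f$ separates $R$.
\item Let $Y$ be complete, let $\CM$ be a set of maps $Z\to Y$, and let $R_1,R_2,\dots$ be relations. Suppose that for each $k$, every member of $\CM$ is approximable by members of $\CM$ that separate $R_k$. Then every member of $\CM$ is approximable by uniform limits of members of $\CM$ that separate all the $R_k$.
\item Suppose in addition that $Z$ is complete, that $R_k=\{(z,z')\mid d(z,z')\ge1/k\}$, and that the members of $\CM$ are surjective. Then these limits are homeomorphisms.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): We may assume $R\neq\emptyset$. The function
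\[
\delta(y)=\inf_{(z,z')\in R}\max\big(d(f(z),y),d(f(z'),y)\big)
\]
is positive, invariant and $1$-Lipschitz. Take $\eps\le\delta/2$. If $f'\approx_\eps f$, then $d(f,f')\le\frac{10}9\eps\circ f'$. So if $f'(z_j),f'(z_j')\to y$ with $(z_j,z_j')\in R$, then $\delta(y)\le\frac{10}9\eps(y)$, which is absurd.

(ii): Let $f_0\in\CM$ and a gauge $\eps_0$ be given. Inductively choose $f_k\in\CM$ separating $R_k$ with $f_k\approx_{\eps_{k-1}/4}f_{k-1}$, and then a gauge $\eps_k\le\eps_{k-1}/2$ as in (i) for $f_k$ and $R_k$. Then $\eps_k\circ f_k\le\frac34\eps_{k-1}\circ f_{k-1}$. Hence the $f_k$ converge uniformly to a map $f$ with $f\approx_{\eps_k}f_k$ for all $k\ge0$.

(iii): If $f(z_j)$ converges, then $(z_j)_j$ is Cauchy. So $f$ is a closed embedding. As a uniform limit of surjections, it has dense image.
\end{proof}

\begin{lemma}\label{extension}
Let $A$ be a closed invariant subset of a $G$-space $Z$, and let $F$ be a representation. Then every map $f:A\to F$ extends to a map $Z\to F$.
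\end{lemma}
\begin{proof}
We may assume $A\neq\emptyset$ and replace $F$ by its open ball of radius $1/2$. Put $\rho(a,b)=\|f(a)-f(b)\|\le1$. Following Hausdorff, extend $\rho(\cdot,b)$ to $Z$ by
\[
\varphi_b(z)=\inf_{a\in A}\Big(\rho(a,b)+\frac{d(z,a)}{\dist(z,A)}-1\Big),\qquad z\notin A.
\]
Only points $a$ with $d(z,a)\le3\dist(z,A)$ matter in this infimum. It follows that the family $(\varphi_b)_{b\in A}$ is equicontinuous, both off $A$ and at points of $A$. Thus
\[
d'(z,z')=d(z,z')+\sup_b|\varphi_b(z)-\varphi_b(z')|
\]
is a continuous invariant metric with $\rho^2\le d'$ on $A$.

Minty's theorem \cite{Minty} says that a function from a subset of a metric space to a Hilbert space, which satisfies $\|f(z)-f(z')\|^2\le d'(z,z')$, extends to the whole space subject to the same inequality. The set of all such extensions is convex, and compact for pointwise weak convergence. The group $G$ acts on it by conjugation, and the Markov--Kakutani theorem yields an equivariant extension. To obtain values in the open ball, compose with the radial retraction onto the closed ball and divide by $1+\dist(\cdot,A)$.
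\end{proof}

The following facts are classical for the trivial group, see \cite{BessagaPelczynski}.

\begin{lemma}\label{model}
Let $E$ be a representation that contains $\IR$ and is linearly isometric to $\ell^2(E)$. Let $S$ be its unit sphere and $D$ its closed unit ball. Then $E\cong S\cong D$, and there is a homeomorphism $D\to E\times E$ carrying $S$ onto $E\times\{0\}$.
\end{lemma}
\begin{proof}
We first remove the origin by Bessaga's method \cite{Bessaga}. Write $E=E_0\oplus\ell^2$, let $(e_n)_n$ be the basis of $\ell^2$, and define an invariant norm by
\[
N\Big(v+\sum_n x_ne_n\Big)^2=\|v\|^2+\sum_n64^{-n}x_n^2.
\]
Let $\gamma:(0,\infty)\to\ell^2$ be the piecewise affine path with $\gamma=0$ on $[1/2,\infty)$ and $\gamma(2^{-n-1})=e_1+\dots+e_n$. For $y\in E$, the function $t\mapsto N(y-\gamma(t))$ is $\frac12$-Lipschitz and has a positive limit at $0$. So it has a unique fixed point $t(y)>0$, which depends continuously on $y$. Hence $x\mapsto x+\gamma(N(x))$ is a homeomorphism $E\setminus\{0\}\to E$, with inverse $y\mapsto y-\gamma(t(y))$. It fixes the set $\{N\geq1/2\}$ pointwise. Now conjugate by a radial homeomorphism of $E$ that is the identity near $0$ and carries $D$ onto $\{N\le1\}$. This gives a homeomorphism $D\setminus\{0\}\to D$ fixing $S$.

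Next, identify $E$ with $L^2((0,\infty);E)$. For $e\in S$ there is a unique $t>0$ with $\|1_{(t,\infty)}e\|=t/(2+2t)$, and it depends continuously on $e$. Record $t$, the part of $e$ on $(0,t)$ rescaled to $(0,1)$, and the part on $(t,\infty)$ shifted to $(0,\infty)$, normalizing the last two. This defines a homeomorphism $S\to(0,\infty)\times S\times S$, whose inverse is $\frac12$-Lipschitz in the last variable. Iterating in that variable gives
\[
S\cong((0,\infty)\times S)^\IN\cong(E\setminus\{0\})^\IN\cong E^\IN.
\]
Therefore $E\cong E\setminus\{0\}\cong\IR\times E^\IN\cong E^\IN\cong S$. Also $D\cong D\setminus\{0\}\cong E^\IN\times[0,\infty)$, with $S$ corresponding to $E^\IN\times\{0\}$.

Finally, we switch coordinates as in \cite{AndersonSchori}. For $\tau\in[n,n+1]$ and $n\geq 0$, define a homeomorphism $I_\tau:E^\IN\times E\to E^\IN$ by
\[
I_\tau(y,e)=\big(y_1,\dots,y_n,\ (-1)^nce+sy_{n+1},\ -(-1)^nse+cy_{n+1},\ y_{n+2},\dots\big),
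\]
where $c$ and $s$ are the cosine and sine of $\pi(\tau-n)/2$. These maps and their inverses depend continuously on $\tau$, and $I_\tau$ keeps the first $\lfloor\tau\rfloor$ coordinates. Given a homeomorphism $\varphi:S\to E$, the formulas
\[
(y,ru)\mapsto\big(I_{1/r}(y,\varphi(u)),r\big)\quad(r>0,\ u\in S),\qquad(y,0)\mapsto(y,0)
\]
thus define a homeomorphism $E^\IN\times E\to E^\IN\times[0,\infty)$. As $E^\IN\cong E$, the claim follows.
\end{proof}

\section{A general position argument}

\begin{nota}
In this section and the next, $H$ is a diffuse representation and $X=H\setminus\{0\}$. We use the norm metric on $X$, and may assume that gauges satisfy $\eps(x)\le\|x\|/10$. Where completeness is needed, we pass to the invariant metric $\|x-y\|+\big|\|x\|^{-1}-\|y\|^{-1}\big|$.

We apply \ref{spectral} with $\Omega$ a countable product of copies of $[-1,1]$, carrying the uniform probability measure. Its coordinates are denoted by $\omega_{n,l}\in\CA$ for $n\ge0$ and $l\ge1$. Let $\IE_l$ be the conditional expectation given all $\omega_{n,l'}$ with $l'<l$. Put
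\[
\Lambda_{n,l}(v)=\tfrac{15}4\int(3\omega_{n,l}^2-1)\,(v|v)\,d\mu .
\]
These functions are uniformly Lipschitz on bounded subsets of $H$, and $\Lambda_{n,l}(v)\to0$ as $l\to\infty$. Lastly, let $w_l(t)=\cos(\pi(t-l)/2)$ for $|t-l|\le1$, and $w_l(t)=0$ otherwise. Note that $\sum_lw_l(t)^2=1$ for $t\geq 1$, and that $w_l(t)^2\ge1/2$ if $|t-l|\le1/2$.
\end{nota}

\begin{lemma}\label{noise}
Let $Z$ be a $G$-space, and let $f,a_0,a_1,\ldots:Z\to H$ be maps such that locally all but finitely many $a_n$ vanish. Let $\beta>0$ and $\nu\ge2$ be continuous invariant functions on $Z$. Then there is a continuous invariant function $t\ge\nu$ such that the map
\[
\tilde f(z)=f(z)+\sum_{n,l}w_l(t(z))\,\omega_{n,l}\,a_n(z)
\]
satisfies the following at every point of $Z$:
\begin{enumerate}
\item $\|\tilde f-f\|^2\le\frac13\sum_n\|a_n\|^2+2\beta$.
\item $\big|\Lambda_{n,l}(\tilde f)-w_l(t)^2\|a_n\|^2\big|\le15\beta$ for all $n$ and all $l>t-2$.
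\item For all $n$, all $g\in G$ and all $\lambda>0$, we have
\[
\|ga_n-a_n\|^2\le\lambda^{-2}\big(\|g\tilde f-\tilde f\|^2+8\beta\big)+6\lambda\|a_n\|^2+4\beta.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a_{-1}=f$. The invariant functions
\[
\Delta_l=\sum_{n,n'\ge-1}\big\|(a_n|a_{n'})-\IE_l(a_n|a_{n'})\big\|_1
\]
are equicontinuous on $Z$, and tend to $0$ pointwise by martingale convergence. So we can choose $t\ge\nu$ such that $\Delta_l(z)\le\beta(z)$ whenever $l>t(z)-2$.

Fix $z$ and let $l_0$ be the least integer above $t-2$. The matrix $\Gamma_{nn'}=\IE_{l_0}(a_n|a_{n'})$ is positive semidefinite almost everywhere, and it does not depend on the variables $\omega_{n,l}$ with $l\ge l_0$. Put $\xi_{-1}=1$ and $\xi_n=\sum_lw_l(t)\omega_{n,l}$, so that $|\xi_n|\le\sqrt2$. Then $(\tilde f|\tilde f)$ is within $2\beta$ in $L^1$ of
\[
Q=\sum_{n,n'\ge-1}\xi_n\xi_{n'}\Gamma_{nn'}.
\]
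The same computation without the index $-1$ gives (i), because the $\xi_n$ for $n\geq0$ are independent with mean $0$ and variance $1/3$.

For $l\ge l_0$, the function $Q$ is a quadratic polynomial in $\omega=\omega_{n,l}$ with leading coefficient $w_l(t)^2\Gamma_{nn}$. The integrals of $\frac{15}4(3\omega^2-1)$ against $1,\omega,\omega^2$ are $0,0,1$. As this weight is bounded by $15/2$, we obtain (ii).

For (iii), choose $l$ with $w_l(t)^2\ge1/2$ and put $B=\{Q<\lambda^2\Gamma_{nn}\}$. Fix all variables except $\omega_{n,l}$. By the triangle inequality for the seminorm defined by $\Gamma$, two values of $\omega_{n,l}$ that give points of $B$ differ by less than $2\sqrt2\lambda$. Hence $\int_B\Gamma_{nn}\,d\mu\le\sqrt2\lambda\|a_n\|^2$. Using \eqref{eq:disp}, we get
\[
\|ga_n-a_n\|^2\le\int c_g\Gamma_{nn}\,d\mu+4\beta\le\lambda^{-2}\int c_gQ\,d\mu+6\lambda\|a_n\|^2+4\beta,
\]
and $\int c_gQ\,d\mu\le\|g\tilde f-\tilde f\|^2+8\beta$.
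\end{proof}

\begin{lemma}\label{local}
Let $Z$ be $H$-admissible and $k\in\IN$. There are a locally finite partition of unity $(\chi_n)_{n\ge1}$ by invariant functions, maps $b_n:Z\to H$ and numbers $\delta_n\in(0,1]$ with the following properties. Whenever $\chi_n(z),\chi_n(z')>0$, we have $\|b_n(z)\|=1$ and $\dist(Gz,z')<1/k$, and
\[
\|gb_n(z)-b_n(z)\|<\delta_n\implies d(gz,z)<1/k\qquad(g\in G).
\]
\end{lemma}
\begin{proof}
Given $z_0\in Z$, choose a unit vector $v$ with $\CR(v)=\CR(z_0)$. The assignment $gz_0\mapsto gv$ is well-defined and uniformly continuous. It extends to the orbit closure, and by \ref{extension} to a map $b:Z\to H$. Dividing by $\max(\|b\|,1/2)$, we may assume $\|b\|=1$ near $z_0$.

Choose $\delta\le1$ such that $\|gv-v\|<3\delta$ implies $d(gz_0,z_0)<1/(2k)$. Let $B$ be an open ball about $z_0$ of radius less than $1/(4k)$, on which $\|b\|=1$ and $\|b-v\|<\delta$. Then $b$ and $\delta$ have the stated properties on $B$, and also on $GB$ since $G$ is abelian. The sets $GB$ are open for the pseudometric $\dist(Gz,Gz')$, so there is a partition of unity as required.
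\end{proof}

\begin{cor}\label{nonzero}
Let $Z$ be $H$-admissible. For every map $f:Z\to H$ there is a nowhere vanishing map $\tilde f$ with $\|\tilde f-f\|\le1/8$. In particular, there is a map $Z\to S(H)$.
\end{cor}
\begin{proof}
Use \ref{local}, and apply \ref{noise} with $a_0=0$, $a_n=\chi_nb_n/8$ and $\beta=10^{-4}\max_n\chi_n^2$. The estimate follows from \ref{noise}(i). By \ref{noise}(ii), at each point some $\Lambda_{n,l}(\tilde f)$ is positive.
\end{proof}

On a $G$-space $Z$, consider the increasing sequence of relations
\[
P_k=\big\{(z,z')\ \big|\ \dist(Gz,z')\ge1/k\big\}\cup\big\{(z,gz)\ \big|\ g\in G,\ d(z,gz)\ge1/k\big\}.
\]

\begin{lemma}\label{separate}
Let $Z$ be $H$-admissible and $k\in\IN$. Every map $f:Z\to X$ is approximable by maps that separate $P_k$.
\end{lemma}
\begin{proof}
Let $\eps$ be a gauge and put $\alpha=\eps\circ f$. Take $\chi_n,b_n,\delta_n$ from \ref{local}, and a map $b_0:Z\to S(H)$ from \ref{nonzero}. Choose $\nu\geq 2$ and $\beta$ such that
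\[
\nu(z)\ge n\quad\text{and}\quad\beta(z)\le10^{-4}\,\delta_n^6\,\alpha(z)^2\nu(z)^{-2}\qquad\text{whenever }\chi_n(z)>0.
\]
Apply \ref{noise} with $a_0=\alpha b_0$ and $a_n=\alpha\chi_nb_n$ for $n\geq1$. By \ref{noise}(i), we have $\tilde f\approx_\eps f$. Suppose that $(z_j,z_j')\in P_k$ and $\tilde f(z_j),\tilde f(z_j')\to x\in X$. Discarding finitely many terms, we may assume that $\alpha(z_j)$ and $\alpha(z_j')$ lie between $0.8\,\eps(x)$ and $1.2\,\eps(x)$.

We first compare the values of $t$. Let $l_j$ be an integer nearest to $t(z_j)$. By \ref{noise}(ii), we have $\Lambda_{0,l_j}(\tilde f(z_j))\ge0.3\,\eps(x)^2$. As $\Lambda_{0,l}(x)\to0$, the $l_j$ are bounded, and hence so is $\nu(z_j)$. If $t(z_j)\ge t(z_j')+3/2$, then $l_j\geq t(z_j')+1$ and thus $\Lambda_{0,l_j}(\tilde f(z_j'))\le0.003\,\eps(x)^2$. This is impossible for large $j$. By symmetry, $\nu(z_j')$ is bounded as well, and $|t(z_j)-t(z_j')|<3/2$ for large $j$. In particular, $l_j>t(z_j')-2$.

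Next we compare the orbits. As $P_k$ is symmetric, we may assume $\nu(z_j)\le\nu(z_j')$. After passing to a subsequence, there is a fixed $n\geq1$ with $\chi_n(z_j)\ge1/\nu(z_j)$ for all $j$. Then \ref{noise}(ii) gives
\[
\Lambda_{n,l_j}(\tilde f(z_j))\ge0.3\,\eps(x)^2\nu(z_j)^{-2}.
\]
If $\chi_n(z_j')=0$, it also gives $\Lambda_{n,l_j}(\tilde f(z_j'))\le0.003\,\eps(x)^2\nu(z_j)^{-2}$. Since $\nu(z_j)$ is bounded, we conclude that $\chi_n(z_j')>0$ for large $j$. Therefore $\dist(Gz_j,z_j')<1/k$. The definition of $P_k$ now forces $z_j'=g_jz_j$ for some $g_j\in G$.

Finally, we have $\|g_j\tilde f(z_j)-\tilde f(z_j)\|\to0$. The norms $\|a_n(z_j)\|$ are bounded away from zero, and $\beta(z_j)\le10^{-4}\delta_n^6\|a_n(z_j)\|^2$. Apply \ref{noise}(iii) with $\lambda=\delta_n^2/12$ and divide by $\|a_n(z_j)\|^2$. This yields
\[
\limsup_j\|g_jb_n(z_j)-b_n(z_j)\|^2\le\big(0.12+\tfrac12\big)\delta_n^2<\delta_n^2.
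\]
So $d(z_j,z_j')<1/k$ for large $j$, a contradiction.
\end{proof}

\begin{defi}[cf.~\cite{BBMW}]
A closed invariant set $K\subset X$ is a \emph{strong $Z$-set} if the identity of $X$ is approximable by maps $\kappa:X\to X$ with $\overline{\kappa(X)}\cap K=\emptyset$.
\end{defi}

\begin{theorem}\label{embedding}
Let $Z$ be complete and $H$-admissible. Then every map $f:Z\to X$ is approximable by closed embeddings whose images are strong $Z$-sets.
\end{theorem}
\begin{proof}
We first show that a map $i$ from a complete $G$-space to $X$, which separates all $P_k$, is a closed embedding. If $i(z)=i(z')$, then $g_jz\to z'$ for some $g_j\in G$. Hence $i(g_jz)\to i(z)$, which forces $g_jz\to z$. So $i$ is injective. Now suppose $i(z_j)\to x$. Then $\dist(Gz_j,z_{j'})\to0$ as $j,j'\to\infty$. After passing to a subsequence, there are $g_j\in G$ and a point $z$ with $g_jz_j\to z$. The points $y_j=g_j^{-1}z$ satisfy $d(y_j,z_j)\to0$ and $i(y_j)\to x$. As they lie in a single orbit, they form a Cauchy sequence. Thus $(z_j)_j$ has a convergent subsequence, as required.

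Consider the $H$-admissible space $W=Z\sqcup(X\times[0,\infty))$ with a complete invariant metric, and its closed subspaces $W_m=Z\sqcup(X\times[0,m])$. Let $\CM$ be the set of maps $F:W\to X$ such that
\[
\sup\big\{e^s\|F(x,s)-x\|/\|x\|\ \big|\ x\in X,\ s\le m\big\}<1/2\qquad\text{for all }m\in\IN.
\]
It contains the map given by $f$ on $Z$ and by the projection on $X\times[0,\infty)$. Given $F\in\CM$ and $k\in\IN$, use \ref{separate} to find $F'\approx_\eps F$ separating $P_k$. Let $\lambda:W\to[0,1]$ be a continuous invariant function that is $1$ on $W_k$ and $0$ outside $W_{k+1}$. Then $F+\lambda(F'-F)$ is $\eps$-close to $F$ and separates $P_k\cap(W_k\times W_k)$. It belongs to $\CM$ provided that $\eps(x)\le c\|x\|$ for a sufficiently small constant $c$.

By \ref{baire}(ii), we can therefore approximate $f$ by the restriction of a map $F:W\to X$ that is a closed embedding on every $W_m$ and satisfies $\|F(x,s)-x\|\le e^{-s}\|x\|/2$. Given a gauge $\eps$, put $s(x)=\log(\|x\|/\eps(x))$ and $\kappa(x)=F(x,s(x))$. Then $\kappa\approx_\eps\mathrm{id}_X$. If $\kappa(x_j)$ converges in $X$, then $s(x_j)$ is bounded. So the limit lies in $F(X\times[0,m])$ for some $m$, and this set is disjoint from $F(Z)$.
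\end{proof}

\section{An equivariant absorption theorem}

\begin{nota}\label{setting}
Let $F$ be a representation with $\CR(F)\subset\CR(H)$. Put $E=\ell^2(H\oplus F\oplus\IR)$, with unit sphere $S$ and closed unit ball $D$. The space $Z=X\times S$ is $H$-admissible by \ref{spectral}. Every projection onto a first coordinate in $X$ is denoted by $p$.

We fix a bounded closed embedding $\iota:X\to E$. For example, one can take $\iota(x)=(x/\|x\|,\gamma(\|x\|))\in H\oplus\ell^2$, where $\gamma$ is a bounded closed embedding of $(0,\infty)$ into $\ell^2$.
\end{nota}

\begin{rem}\label{horizontal}
Let $V$ be a representation and $b:V\to H$ a map. Let $\beta:X\to[0,\infty)$ be invariant and $\frac12$-Lipschitz, with $\beta(x)\le\|x\|/2$. Write $T(x,v)$ for the vector $b(v)$, shortened to length $\beta(x)$ if it is longer. Then $T$ is continuous, is $\frac12$-Lipschitz in $x$, and extends by $T(0,v)=0$. By the contraction principle,
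\[
(x,v)\mapsto(x+T(x,v),v)
\]
is a homeomorphism of $X\times V$. We call it the \emph{horizontal move} given by $b$ and $\beta$.
\end{rem}

The following is an instance of Klee's method of extending homeomorphisms.

\begin{lemma}[cf.~\cite{Klee}]\label{straighten}
There is a fixed vector $o\in S$ with the following property. For every gauge $\eps$ on $X$, there are a closed embedding $i:Z\to X$ onto a strong $Z$-set and a homeomorphism $\theta:X\times D\to X\times S$ such that $p\theta\approx_\eps p$ and $\theta(z)=(i(z),o)$ for all $z\in Z$.
\end{lemma}
\begin{proof}
Choose $i\approx_\eps p|_Z$ by \ref{embedding}. By \ref{model}, we may identify the pair $(D,S)$ with $(E\times E,E\times\{0\})$. First apply $(x,e,e')\mapsto(x,e,e'+\iota(x))$. After this, the projection to $E\times E$ is a closed embedding on the image of $Z$. So \ref{extension} provides a map $b:E\times E\to H$ with $b(e,\iota(x))=i(x,e)-x$.

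Next apply the horizontal move given by $b$ and $\eps$. It takes each $z\in Z$ to a point with first coordinate $i(z)$. The image of $Z$ is now the graph of a map $i(Z)\to E\times E$. Extend this map to $X$ by \ref{extension} and subtract it, so that $z$ is taken to $(i(z),0)$. Finally apply a homeomorphism $E\times E\to S$ from \ref{model}, and let $o$ be the image of $0$.
\end{proof}

\begin{lemma}\label{collapse}
Let $K\subset X$ be a non-empty strong $Z$-set and $d_K=\dist(\cdot,K)$. Consider
\[
Y=\{(x,e)\in X\times E\mid\|e\|=d_K(x)\},\qquad c:X\times S\to Y,\quad c(x,s)=(x,d_K(x)s).
\]
Then $c$ is approximable by homeomorphisms $h$ with $h(x,o)=(x,0)$ for all $x\in K$.
\end{lemma}
\begin{proof}
We apply \ref{baire}(iii) to the maps $c\theta$, where $\theta$ runs through the homeomorphisms of $X\times S$ that fix $K\times\{o\}$ pointwise. As these $\theta$ form a group, it suffices to prove the following. Given a gauge $\eps$ on $Y$ and a closed relation $R$ on $X\times S$ disjoint from the diagonal, there is such a $\theta$ for which $c\theta\approx_\eps c$ and $c\theta$ separates $R$.

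Choose a gauge $\eta$ on $X$ such that for every $x\in K$, we have $\eta(x)\le\eps(x,0)/100$, and the set
\[
O_x=\{(x',s)\mid\|x'-x\|\le2\eta(x),\ \|s-o\|\le2\eta(x)\}
\]
contains no pair of $R$. Choose $\kappa\approx_{\eta/4}\mathrm{id}_X$ with $\overline{\kappa(X)}\cap K=\emptyset$.

Identify $S$ with $E\cup\{\infty\}$ by stereographic projection from $o=\infty$, using that $o^\perp$ is linearly isometric to $E$. Points $s$ with $\|s-o\|\ge\eta(x)$ then correspond to vectors of norm at most $2/\eta(x)$. By \ref{extension}, there is a map $b:E\to H$ that vanishes outside a bounded set and satisfies $b(\iota(x))=\kappa(x)-x$. Let $\Phi$ be the horizontal move given by $b$ and $\beta=\frac14\max(2\eta-d_K,0)$. If $d_K(x)\le\eta(x)$, then $p\Phi(x,\iota(x))=\kappa(x)$.

We can therefore choose continuous invariant functions $\lambda:X\to(0,1]$ and $\zeta:X\to[0,1]$ as follows. Where $d_K\ge2\eta$, we have $\lambda=1$ and $\zeta=0$. Where $d_K\le\eta$, we have $\zeta=1$, and $\lambda$ is so small that
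\begin{equation}\label{eq:push}
\|p\Phi(x,\lambda(x)e+\iota(x))-\kappa(x)\|\le\tfrac12d_K(\kappa(x))\qquad\text{for }\|e\|\le2/\eta(x).
\end{equation}
Define $\theta(x,e)=\Phi(x,\lambda(x)e+\zeta(x)\iota(x))$ and $\theta(x,\infty)=(x,\infty)$. This is a homeomorphism of $X\times S$. It is the identity where $d_K\ge2\eta$, and it moves first coordinates by at most $\eta/2$.

If $\theta$ moves $(x,s)$, then the first coordinates before and after the move are within $4\eta(x_0)$ of some $x_0\in K$. So both $c(x,s)$ and $c\theta(x,s)$ are within $8\eta(x_0)$ of $(x_0,0)$. This shows $c\theta\approx_\eps c$.

Suppose that $p\theta(x_j,s_j)\to y\in K$. We claim that $(x_j,s_j)\in O_y$ for large $j$. Indeed, we eventually have $\|x_j-y\|\le\eta(y)$, $\eta(x_j)\le2\eta(y)$ and $d_K(x_j)\le\eta(x_j)$. If $\|s_j-o\|\ge\eta(x_j)$ along a subsequence, then \eqref{eq:push} gives $d_K(\kappa(x_j))\to0$, and then $\kappa(x_j)\to y$. This contradicts the choice of $\kappa$ and proves the claim.

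Hence the images under $c\theta$ of a sequence of pairs in $R$ have no common limit over $K$. They have none over $X\setminus K$ either, because $c$ is a homeomorphism there.
\end{proof}

We now come to the shrinking step, which follows the radial scheme of \cite{Edwards}.

\begin{lemma}\label{shrink}
Let $R$ be a closed relation on $X\times D$ disjoint from the diagonal. Then $p:X\times D\to X$ is approximable by maps $p\theta$ that separate $R$, where $\theta$ is a homeomorphism of $X\times D$.
\end{lemma}
\begin{proof}
Let $\eta_0\leq 1/10$ be a gauge on $X$, as small as we wish, such that no ball of radius $3\eta_0(x)$ about a point $(x,0)$ contains a pair of $R$. By \ref{straighten} and \ref{collapse}, there are a closed embedding $i:Z\to X$ with image $K$, and a homeomorphism $\Psi:X\times D\to Y$, such that $\Psi(z)=(i(z),0)$ for $z\in Z$ and $f:=p\Psi\approx_{\eta_0}p$. By the definition of $Y$, we have
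\begin{equation}\label{eq:boundary}
f(m_j)\to i(z)\implies m_j\to z.
\end{equation}
Moreover, $f$ is approximable by maps $p\theta$. Indeed, if $h$ is a homeomorphism close to $c$, then $ph^{-1}\Psi=pch^{-1}\Psi$ is close to $f$, and $S\cong D$. By \ref{baire}(i), it thus suffices to find a homeomorphism $\vartheta$ of $X\times D$ such that $p\vartheta=p$ and $f\vartheta^{-1}$ separates $R$.

For $m=(x,ru)$ with $r>0$ and $u\in S$, write $z(m)=(x,u)\in Z$. Choose a gauge $\eta\le1/10$ on $Z$ such that no ball of radius $10\eta(x,u)$ about a point $(x,ru)$, with $0\le r\le1$, contains a pair of $R$. We next choose gauges $s_1\le\eta$ and $s_{k+1}\le s_k/2$ on $Z$ such that the collars
\[
O_k=\{m=(x,ru)\mid r>0,\ 1-r<s_k(z(m))\}
\]
have these properties:
\begin{enumerate}[label=(\alph*)]
\item $f|_{O_1}$ separates the relation given by $d(z(m),z(m'))\ge\eta(z(m))^2$.
\item On $f(O_{k+1})$ we have $d_K\le\min(2^{-k},\dist(\cdot,C_k))$, where $C_k$ is the closure in $X$ of $f((X\times D)\setminus O_k)$.
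\end{enumerate}
To get (a), note that $m\mapsto i(z(m))$ separates this relation, as $i$ is a closed embedding. On a thin collar, this map is as close to $f$ as we please, so \ref{baire}(i) applies. We can achieve (b) because $C_k\cap K=\emptyset$ by \eqref{eq:boundary}. Note that (b) implies $\overline{f(O_{k+1})}\cap C_k=\emptyset$.

Define a continuous function $L\geq0$ on $(X\times D)\setminus Z$ as follows. It vanishes outside $O_2$, takes the value $k-2$ where $1-r=s_k(z(m))$ for $k\ge2$, and is affine in $r$ in between. Put
\[
\vartheta(x,ru)=(x,\rho u),\qquad\rho=1-\big(1-\eta_0(x)r\big)\exp\big(-\eta(x,u)L(x,ru)\big),
\]
with $\rho=1$ for $r=1$. The function $\rho$ is continuous on $Z\times[0,1]$, increases strictly from $0$ to $1$ in $r$, and equals $\eta_0(x)r$ for $r\le1/2$. Hence $\vartheta$ is a homeomorphism.

Suppose that $(\vartheta m_j,\vartheta m_j')\in R$ and $f(m_j),f(m_j')\to y\in X$. By \eqref{eq:boundary}, we have $y\notin K$. By (b), some neighbourhood of $y$ misses $f(O_k)$ for all large $k$. It also follows from (b) that for large $j$ and all $k\geq1$, if one of the points $m_j,m_j'$ lies in $O_{k+1}$, then the other lies in $O_k$. Thus $|L(m_j)-L(m_j')|\le2$.

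Fix a large $j$. If $L(m_j)=L(m_j')=0$, then $f\approx_{\eta_0}p$ shows that $\vartheta m_j$ and $\vartheta m_j'$ lie within $3\eta_0(y)$ of $(y,0)$. This is impossible. Otherwise both points lie in $O_1$. We use primes for the quantities attached to $m_j'$. By (a), we have $d(z,z')\le\eta^2$, where $\eta=\eta(z)$. Consequently $|\eta-\eta'|\le\eta^2/10$ and $|r-r'|\le2\eta$, which gives
\[
|\eta_0(x)r-\eta_0(x')r'|\le3\eta,\qquad|e^{-\eta L}-e^{-\eta'L'}|\le2\eta+|\log(\eta'/\eta)|\le3\eta.
\]
So $|\rho-\rho'|\le6\eta$ and $d(\vartheta m_j,\vartheta m_j')\le7\eta$. This contradicts the choice of $\eta$.
\end{proof}

\begin{theorem}\label{absorption}
Let $H$ be a diffuse representation, and let $E$ be as in \ref{setting}. Then the projection $(H\setminus\{0\})\times E\to H\setminus\{0\}$ is approximable by homeomorphisms.
\end{theorem}
\begin{proof}
By \ref{model}, we may replace $E$ by $D$. Let $\CM$ be the set of all $p\theta$, where $\theta$ is a homeomorphism of $X\times D$, and let $R_k$ be as in \ref{baire}(iii) for a complete metric on $X\times D$. Applying \ref{shrink} to $(\theta\times\theta)(R_k)$ shows that $p\theta$ is approximable by members of $\CM$ that separate $R_k$. The claim follows from \ref{baire}(iii).
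\end{proof}

\section{The classification theorem}
\noindent
It remains to compare two representations after stabilization. For this we use a parametrized form of Toru\'nczyk's argument that retracts are factors.

\begin{lemma}[cf.~\cite{Torunczyk74}]\label{swindle}
Let $H'$ be a diffuse representation and $B$ an $H'$-admissible $G$-space. Then $B\times S(H')\times\ell^2(H')\cong B\times\ell^2(H')$.
\end{lemma}
\begin{proof}
The space $B\times H'$ is $H'$-admissible by \ref{spectral}. Apply \ref{nonzero} to its projection onto $H'$. Multiply the resulting perturbation by a cut-off function of $\|y\|$ that is $1$ for $\|y\|\le1/4$ and $0$ for $\|y\|\ge1/2$. The perturbed map still vanishes nowhere. Normalizing it, we get a map $(b,y)\mapsto r_b(y)\in S(H')$ with $r_b(y)=y/\|y\|$ for $\|y\|\ge1/2$. In particular,
\[
\|r_b(y)-y\|\le3\dist(y,S(H')).
\]
Realize $\ell^2(H')$ as the space $V$ of sequences $(t_n)_{n\ge1}$ with $\sum_n4^n\|t_n\|^2<\infty$. For $b\in B$, $x\in S(H')$ and $t\in V$, set
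\[
s_1=x+t_1,\qquad s_{n+1}=x+t_{n+1}-r_b(x+t_n).
\]
Then $\|s_{n+1}\|\le\|t_{n+1}\|+4\|t_n\|$, so $s\in V$.

Conversely, given $b\in B$ and $s\in V$, put $y_1=s_1$ and $y_{n+1}=s_{n+1}+r_b(y_n)$. For $n\ge2$, we have $\dist(y_n,S(H'))\le\|s_n\|$, and thus $\|y_{n+1}-y_n\|\le\|s_{n+1}\|+3\|s_n\|$. So $y_n$ converges to some $x\in S(H')$, locally uniformly in $(b,s)$. The sequence $t_n=y_n-x$ satisfies $\|t_n\|\le4\sum_{m\ge n}\|s_m\|$ for $n\ge2$. It lies in $V$ by Young's inequality.

These constructions are equivariant and mutually inverse. In both directions, each coordinate is continuous, and the above estimates bound the tails of the output in $V$ by a constant times the tails of the input. Hence both are continuous.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $G$ be an abelian group, and let $H$ and $H'$ be diffuse representations of $G$. The following are equivalent:
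\begin{enumerate}
\item There is an equivariant homeomorphism $H\to H'$.
\item $\CR(H)=\CR(H')$.
\item There is an equivariant homeomorphism $h:H\to H'$ with $\frac12\|x\|\le\|h(x)\|\le2\|x\|$ for all $x\in H$.
\end{enumerate}
\end{theorem}
\begin{proof}
The implication from (iii) to (i) is trivial. If $h$ is as in (i), then $h(0)$ is a fixed vector. So $h-h(0)$ is an equivariant homeomorphism that preserves $0$, which gives (ii).

Assume (ii), and put $E=\ell^2(H\oplus H'\oplus\IR)$. Since $E$ absorbs $\ell^2(H)$ and $\ell^2(H')$ as direct summands, two applications of \ref{swindle} give
\[
S(H)\times E\cong S(H)\times S(H')\times E\cong S(H')\times E.
\]
Taking the product with $(0,\infty)$, we obtain a homeomorphism
\[
(H\setminus\{0\})\times E\to(H'\setminus\{0\})\times E
\]
that preserves the norm of the first coordinate. By \ref{absorption}, the two sides are homeomorphic to $H\setminus\{0\}$ and $H'\setminus\{0\}$, respectively, through maps that differ from the projections by at most $\|x\|/10$ at $(x,e)$. The composite $h:H\setminus\{0\}\to H'\setminus\{0\}$ satisfies the inequalities in (iii). So it extends to a homeomorphism by $h(0)=0$.
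\end{proof}

\begin{cor}\label{absorb}
Let $H$ be a diffuse representation and $F$ any representation. Then $H\cong H\oplus F$ if and only if $\CR(F)\subset\CR(H)$. In particular, $H\cong H\oplus H\cong\ell^2(H)$.
\end{cor}
\begin{proof}
Necessity follows as in \ref{main}. If $\CR(F)\subset\CR(H)$, then $H\oplus\ell^2(F)$ is diffuse and has the same rigidity types as $H$, by \ref{spectral}. Thus $H\cong H\oplus\ell^2(F)$, and the right-hand side absorbs $F$ linearly.
\end{proof}

\section{Examples}
\noindent
Let $U$ be a unitary operator without eigenvalues of finite multiplicity, with maximal spectral type $\sigma$. By the spectral theorem, its rigidity types are the sets
\[
\CR_A=\{(n_j)_j\mid z^{n_j}\to1\text{ in $\sigma$-measure on }A\},\qquad\sigma(A)>0.
\]
We begin with the case in which they carry no information. For $G=\IZ$, this case is also accessible through \cite{Henderson}, as explained in the introduction.

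\begin{example}
A unitary operator on a non-zero separable Hilbert space is topologically conjugate to the bilateral shift on $\ell^2(\IZ;\mathbb C)$ if and only if it has no non-zero recurrent vector. Likewise, every strongly continuous unitary flow with absolutely continuous spectrum on such a space is topologically conjugate to the translation flow on $L^2(\IR;\mathbb C)$.
\end{example}
\begin{proof}
An operator without non-zero recurrent vectors has no eigenvalues, and its only rigidity type consists of the sequences that are eventually zero. For the flows, the Riemann--Lebesgue lemma shows that the only rigidity type consists of the null sequences. Now apply \ref{main}.
\end{proof}

\begin{example}
Let $\lambda\in\IT$ have infinite order, and let $U$ be diagonal with eigenvalues $\lambda^2$ and $\lambda^3$, each of infinite multiplicity. We have $\lambda^{n_j}\to1$ if and only if $\lambda^{2n_j}\to1$ and $\lambda^{3n_j}\to1$. So $U$ is topologically conjugate to $U\oplus\lambda$ by \ref{absorb}. In contrast to the theorem of Kuiper--Robbin, eigenvalues of infinite order are therefore not topological invariants.
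\end{example}

At the other extreme, the rigidity types can determine the spectral measure. Call $U$ a \emph{Kronecker operator} if it is multiplication by $z$ on $L^2(\IT,\sigma)$, where $\sigma$ is a non-atomic probability measure such that the powers of $z$ are dense in the group $L^0(\sigma;\IT)$ for convergence in measure. This holds for every non-atomic probability measure on a Kronecker set, see \cite[Chapter 5]{Rudin}.

\begin{prop}
Two Kronecker operators are topologically conjugate if and only if they are conjugate by a real-linear isometry.
\end{prop}
\begin{proof}
Suppose that the operators $U$ and $V$, with measures $\sigma$ and $\tau$, are topologically conjugate. By density of the powers, we have $\CR_A\subset\CR_B$ if and only if $B\subset A$ up to null sets. So the equality of the sets of rigidity types gives an isomorphism $\Theta$ between the two measure algebras. It induces an isomorphism of topological groups $\Theta_*:L^0(\sigma;\IT)\to L^0(\tau;\IT)$.

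Since the smallest rigidity types agree, the assignment $z^n\mapsto z^n$ extends to a second such isomorphism $\Phi$. Approximating $f$ by powers of $z$ shows that $f=1$ on $A$ if and only if $\Phi(f)=1$ on $\Theta(A)$. Hence the automorphism $\Psi=\Theta_*^{-1}\Phi$ preserves the sets $\{f=1\}$.

By the spectral theorem for representations of $\IT$, there is a measurable integer-valued function $m$ with $\Psi(c)=c^m$ for all constants $c\in\IT$. As $c^m\ne1$ almost everywhere for each $c\ne1$, we have $m=\pm1$. It follows that $\Psi(f)=f^m$ for simple functions $f$, and then for all $f$. Thus $z=\Theta_*(z^m)$, so $V$ is unitarily equivalent to multiplication by $z^m$ on $L^2(\IT,\sigma)$. Complex conjugation of functions on the set $\{m=-1\}$ carries this operator to $U$. The converse is trivial.
\end{proof}

A Cantor Kronecker set in the upper half-circle carries continuum many mutually singular non-atomic measures. So there are continuum many topological conjugacy classes of unitary operators with continuous spectrum. By \ref{absorb}, each class contains all countable multiples of its members.

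The hypothesis on eigenvalues cannot be dropped from \ref{main}, as a rotation of the plane and its double show. This leaves the following case open.

\begin{question}
Which invariants, in addition to the rigidity types, are needed to classify unitary operators that have eigenvalues of finite multiplicity but no non-zero periodic vectors?
\end{question}

\end{document}
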